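\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title{Triality and the Theta Function of Degree Eighteen}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove linear relations among Fourier coefficients of the theta function on the $18$-fold cover of $SL_2$ which the Hecke operators leave undetermined. The simplest says that, for suitable vectors at the bad places, the coefficient at $\fp^8$ is twice the coefficient at $\fp^2$ multiplied by a cubic and a quadratic Gauss sum. The relations are global: the two values are independent in the local Whittaker models. We obtain them by realizing the theta function as a Fourier--Jacobi coefficient of the theta representation of the $9$-fold cover of $G_2$. Its coefficients at squares then inherit an action of the symmetric group $S_3$, which we compute at every unramified place.
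\end{abstract}

\noindent
MSC2020 Subject Classification: Primary 11F70; Secondary 11F27, 11F30, 11F55

\section{Introduction}

The subject of this paper is a hidden symmetry of the Fourier coefficients of one of Kubota's theta functions. We first recall why such symmetries are hard to find.

Let $F$ be a number field containing the $2n$-th roots of unity. The theta functions of degree $n$ are the residues of Kubota's Eisenstein series \cite{Ku} on the $n$-fold cover of $SL_2$ or $GL_2$. For $n=2$ they are the series of Jacobi, and for $n=3$ Patterson \cite{Pa} showed that their coefficients are cubic Gauss sums. Kazhdan and Patterson \cite{K-P} explained both results by the uniqueness of local Whittaker models, and showed that uniqueness fails on $GL_2$ once $n\geq4$. From then on the Hecke operators give only a periodicity and a reflection in the exponent of each prime (see Hoffstein \cite{Ho}). Any further relation must have a global cause.

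Such relations were conjectured for $n=4$ by Patterson (see \cite{E-P}) and for $n=6$ by Chinta, Friedberg and Hoffstein \cite{CFH}; see also \cite{Br-H}. Friedberg and Ginzburg \cite{FG1} proposed to compare theta coefficients on different groups by means of global integrals, in analogy with the descent of Ginzburg, Rallis and Soudry \cite{GRS}. In \cite{FG2} they applied this idea to the two conjectures, descending from covers of $SO_7$ and $Sp_4$. They obtained square integrable functions with the predicted behavior at a set of primes of positive density, but did not identify these with the theta functions. That paper is the closest predecessor of this one, and the use of a Fourier--Jacobi descent for this purpose is due to its authors. We know of no linear relation beyond the Hecke relations, proved or conjectured, in the literature on these theta functions for $n>6$.

We take $n=18$. Let $\tau_f(\fm)$ be the normalized coefficient of a theta function $f$ at a square ideal $\fm$. The Hecke relations reduce the exponent of each good prime $\fp$ to one of $0,2,4,6,8$. Our main result is that the exponent $8$ can be removed from this list. Suppose that $F=\mathbb{Q}(\mu_{36})$. Let $f$ be a theta function which is unramified at the primes not dividing $6$, and whose components above $2$ are certain analogues of Kohnen's plus vectors. Theorem~\ref{main} states that $f$ is a sum of two such theta functions $f_+$ and $f_-$ with
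\begin{equation}\label{intro}
\tau_{f_+}(\fk\fp^8)=2\,\kappa(\fp)\,\tau_{f_+}(\fk\fp^2),\qquad
\tau_{f_-}(\fk\fp^8)=-\kappa(\fp)\,\tau_{f_-}(\fk\fp^2).
\end{equation}
Here $\fp$ is any prime not dividing $6$, and $\kappa(\fp)$ is the product of a normalized cubic and a normalized quadratic Gauss sum. The ideal $\fk$ is any square prime to $6\fp$ in which no exponent is $2$ modulo $6$. More generally, for coprime squarefree $\fa$ and $\fb$ prime to $6$,
\begin{equation}\label{intro2}
\tau_{f_+}(\fa^2\fb^8)=\kappa(\fb)\sum_{\fb=\fb_1\fb_2}A(\fa,\fb_1,\fb_2),
\end{equation}
where $A$ is symmetric in its {\sl three} arguments. Theorem~\ref{general} gives the same relations over every number field containing $\mu_{36}$, at every level. In that generality $f_\pm$ may also involve the cuspidal theta functions of Flicker \cite{Fl}.

The proof uses the theta representation $\Theta$ of the $9$-fold cover of $G_2$, and the Fourier--Jacobi coefficient that occurs in Ginzburg's integral \cite{Gi} for the standard $L$-function of $G_2$. This coefficient lives on the $18$-fold cover of $SL_2$. Since $\Theta$ is not generic, its constant term can be computed, and it has the exponent of Kubota's theta function. Its Whittaker coefficients at squares unfold to the Fourier coefficient of $\Theta$ attached to a binary cubic form with three rational roots. The group $S_3$ permutes the roots. One transposition comes from the center of $SL_2$, and the elements of order three produce \eqref{intro}.

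The degree $18$ was suggested by the connection between metaplectic Whittaker functions and quantum groups at roots of unity (see Buciumas and Patnaik \cite{B-P}). At level $16$ the affine algebra of $\mathfrak{sl}_2$ has the exceptional modular invariant of type $E_7$ \cite{CIZ}. Moore and Seiberg \cite{M-S} traced it to a symmetry which exchanges the highest weight $2$ with one half of the highest weight $8$. Morrison, Peters and Snyder \cite{MPS} relate this symmetry to triality and derive from it an identity between colored Jones polynomials. Equation \eqref{intro} is an arithmetic counterpart of their identity. The analogy is not used in the proofs.

Our results relate undetermined coefficients to one another. They do not evaluate any of them, they concern only square indices, and they do not address the two conjectures stated in \cite{FG1}.

Section~\ref{notation} fixes notation and collects the facts that we quote. The descent integral is defined in Section~\ref{integral} and unfolded in Section~\ref{unfolding}. Section~\ref{local} computes the action of $S_3$ at the unramified places. In Section~\ref{global} we identify the descent and prove the two theorems. Section~\ref{nontrivial} shows that the relations have no local explanation.

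\section{Notation}\label{notation}

Let $F$ be a number field containing $\mu_{36}$, with adeles $\A$, and let $\psi$ be a nontrivial character of $F\backslash\A$. Additive measures are self-dual. We write $(\ ,\ )$ for the Hilbert symbol of order $18$, local or global, viewed in $\C^\times$ through any fixed embedding. Since $-1$ is an $18$-th power, $(-1,t)=(t,t)=1$. At a finite place, $\OO$ is the ring of integers, $\fp=\varpi\OO$ is its maximal ideal and $q=\#\OO/\fp$. The uniformizers $\varpi$ are fixed throughout.

Let $S$ be a finite set of places containing the archimedean places, those above $6$, and those where the conductor of $\psi$ is not $\OO$. For $\fp\notin S$ put
\[
g_i(\fp)=q^{-1/2}\sum_{a\in(\OO/\fp)^\times}(a,\varpi)^i\,\psi(a/\varpi),\qquad \kappa(\fp)=g_6(\fp)\,g_9(\fp),
\]
and extend $\kappa$ multiplicatively. The cubic sum $g_6$ is also defined, and nonzero, at a place above $2$ where $\psi$ has conductor $\OO$.

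\medskip\noindent{\bf The group $SL_2$.}
Let $L=SL_2$ and let $\tilde L$ be its $18$-fold cover \cite{Ma}. The unipotent elements $n(b)$ and $\bar n(b)$ lift canonically, and $N$ denotes the group of the $n(b)$. Put $w(t)=n(t)\bar n(-1/t)n(t)$, $w=w(1)$ and $h(t)=w(t)w^{-1}$. The cover is normalized by $h(t)h(t')=(t,t')h(tt')$. The center of the covering torus lies over the $h(t)$ with $t$ a ninth power.

Let $\gamma_\psi(t)=\pm1$ be the normalized Weil index. For $\fp\notin S$ we have $\gamma_\psi(\varpi)=g_9(\fp)$. Consider the Eisenstein series induced from the genuine character $h(t)\mapsto\gamma_\psi(t)|t|^{1+s}$ of the center of the torus. Its residues at $s=1/18$ form the {\sl theta representation} $\vartheta\cong\otimes_v\vartheta_v$, whose vectors we take to be $K_\infty$-finite. The factor $\vartheta_v$ is the unique irreducible subrepresentation of the principal series induced, without normalization, from
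\begin{equation}\label{exceptional}
h(t)\mapsto\gamma_\psi(t)\,|t|^{17/18}\qquad\text{($t$ a ninth power).}
\end{equation}
See \cite{K-P} and \cite{Ga2}. For an automorphic function $f$ on $\tilde L(\A)$ put
\[
W_f(g)=\int_{F\backslash\A}f(n(b)g)\,\psi(-b/4)\,db.
\]
If $f$ is unramified outside $S$ and $\fm=\prod_{\fp\notin S}\fp^{2j_\fp}$, define
\[
\tau_f(\fm)=(\mathrm{N}\fm)^{1/2}\,W_f\Big(\prod_{\fp\notin S}h(\varpi_\fp^{\,j_\fp})\Big).
\]
The element $h_v(-1)$ is central of order two. We call a vector or a representation {\sl even} or {\sl odd} at $v$ according as this element acts by $1$ or by $-1$. By \eqref{exceptional}, $\vartheta$ is even everywhere.

\medskip\noindent{\bf The group $G_2$.}
Let $G$ be the split group of type $G_2$, with maximal torus $T$ and simple roots $\alpha$ (short) and $\beta$ (long). Put $\eta=2\alpha+\beta$ and $\delta=3\alpha+\beta$. We write $(a,b)$ for the cocharacter $a\alpha^\vee+b\beta^\vee$. Thus $\delta^\vee=(1,1)$ and $\eta^\vee=(2,3)$, and the roots take the following values on $(a,b)$:
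\begin{equation}\label{table}
\begin{array}{c|c|c|c|c|c}
\alpha&\alpha+\beta&\eta&\beta&\delta&3\alpha+2\beta\\ \hline
2a-b&b-a&a&2b-3a&3a-b&b
\end{array}
\end{equation}
Let $\tilde G$ be the $9$-fold cover, with Steinberg elements $x_\rho(t)$, $w_\rho(t)$ and $h_\rho(t)$. We normalize it so that $h_\rho(t)h_\rho(t')h_\rho(tt')^{-1}$ equals $(t,t')^{10}$ for long roots $\rho$. For short roots it is then $(t,t')^{30}=(t,t')^{12}$. At a finite place $v\nmid3$ the cover splits over $K=G(\OO)$. The elements $\varpi^{(a,b)}=h_\alpha(\varpi)^ah_\beta(\varpi)^b$ define a Weyl-equivariant homomorphism from the cocharacter lattice to $\tilde T$, and $h_\rho(\varpi)=\varpi^{\rho^\vee}$ for every root.

We shall use a second system of simple roots, $\{\eta,-\delta\}$. Its maximal unipotent subgroup is $N'=U'x_\eta$, where $U'$ has the roots $-\delta,-\alpha,\alpha+\beta,3\alpha+2\beta,\beta$. Let $M'$ be the Levi subgroup with roots $\pm\eta$.

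Let $\Theta\cong\otimes_v\Theta_v$ be the theta representation of $\tilde G(\A)$, the multiple residue of the Borel Eisenstein series \cite{Ga2}. Its constant term along $N'$ transforms under the center of $\tilde T$ by the single genuine character $\chi$ with $\chi(h_\eta(t^3))=|t|^2$ and $\chi(h_{-\delta}(t^9))=|t|^8$. Equivalently,
\begin{equation}\label{chi}
\chi(h_\alpha(t^3))=|t|^{-10},\qquad \chi(h_\beta(t^9))=|t|^{22}.
\end{equation}
For finite $v\nmid3$ the representation $\Theta_v$ is irreducible and has a $K$-fixed vector $\theta_0$. The center of $\tilde T$ acts by $\chi$ on its unnormalized Jacquet module along $N'$ (\cite{K-P}, Theorem I.2.9; for general groups see \cite{Ga3}).

For these $v$ the representation $\Theta_v$ has no Whittaker functional. By Gao \cite{Ga1}, Theorem 1.1, it suffices to check that the Weyl group has no free orbit on the cocharacters modulo $3\Z\alpha^\vee+9\Z\beta^\vee$. (The action there is shifted by the half sum of the positive coroots, which for $G_2$ is a cocharacter.) A class is fixed by a reflection if a short root takes on it a value divisible by $3$, or a long root a value divisible by $9$. If no short root does, then by \eqref{table} we have $3\nmid a$ and $b=3b'$. One of $2b'-a$, $a-b'$, $b'$ is then divisible by $3$, so a long root does. It follows that $\Theta$ is not globally generic either.

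Finally, let $\pi$ be a smooth genuine representation of $\tilde G$ or $\tilde L$ at a finite place prime to the degree of the cover. Let $N_0$ be $N'$ or $N$ respectively, and let $I_1$ be the pro-$p$ Iwahori subgroup containing $N_0(\OO)$. Suppose that $u$ is fixed by the intersection $I_1^-$ of $I_1$ with the opposite Borel subgroup, and that $u$ has zero image in $\pi_{N_0}$. Its average over $N_0(\OO)$ is then $I_1$-fixed and also has zero image. So this average is killed by the Hecke operator $I_1tI_1$ for sufficiently dominant $t$. That operator is invertible, by the Iwahori--Matsumoto presentation in \cite{GGK}, Section 3. This proves

\begin{lemma}\label{iwahori}
If $u$ is fixed by $I_1^-$ and has zero image in $\pi_{N_0}$, then $\int_{N_0(\OO)}nu\,dn=0$.
\end{lemma}

\section{The Integral}\label{integral}

Let $U$ be the Heisenberg subgroup of $G$, with roots $\beta+i\alpha$ ($0\le i\le3$) and $3\alpha+2\beta$. Let $u_i$ be the coordinate of $u\in U$ at $\beta+i\alpha$. A polynomial $Q=\sum a_iX^i$ of degree at most three defines the character $\psi_Q(u)=\psi(\sum a_iu_i)$. We choose the signs in the Chevalley basis so that
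\begin{equation}\label{translate}
\psi_Q(x_\alpha(r)\,u\,x_\alpha(-r))=\psi_{Q(X+r)}(u).
\end{equation}
The Levi subgroup $GL_2$ with roots $\pm\alpha$ acts on these characters through its twisted action on binary cubic forms \cite{GGS}. For $\theta\in\Theta$ put
\[
\theta^Q(g)=\int_{U(F)\backslash U(\A)}\theta(ug)\,\psi_Q(u)^{-1}\,du.
\]

Let $P=X-X^2$, the cubic form with roots $0,1,\infty$, and put $\FF(\theta)=\theta^P(1)$. The stabilizer of $P$ is a copy of $S_3$ in $GL_2(\Z)$. It is generated by two transpositions. The first is $s=x_\alpha(1)h_\beta(-1)$, which sends $Q$ to $Q(1-X)$. The second is an integral representative $s'$ of the reflection in $\alpha$, which sends $Q$ to $-X^3Q(1/X)$. Put $\sigma=ss'$.

Since $H^1(S_3,\mu_9)=H^2(S_3,\mu_9)=0$, this group lifts uniquely to each $\tilde G(F_v)$. For finite $v\nmid3$ the lift lies in $K$, and the product of the local lifts is the lift of $S_3\subset G(F)$. Therefore
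\begin{equation}\label{invariance}
\FF(\rho\,\theta)=\FF(\theta)\qquad\text{for $\rho\in S_3$, acting at all places at once.}
\end{equation}

Identify $L$ with the subgroup of $G$ generated by $x_{\pm\beta}$, so that $n(b)=x_\beta(b)$. Let $V$ be the unipotent subgroup whose roots are the positive roots other than $\beta$. Its quotient by the root groups of $\delta$ and $3\alpha+2\beta$ is a three dimensional Heisenberg group. So $V$ and the double cover of $L$ act on Schwartz functions by a Weil representation $\omega$. For $u\in U$ it is given by
\begin{gather*}
\omega(x_\alpha(r'))\phi(r)=\phi(r+r'),\qquad \omega(u)\phi(r)=\psi_{(X+r)^2}(u)\,\phi(r),\\
\omega(h(t))\phi(r)=\gamma_\psi(t)\,|t|^{1/2}\phi(tr).
\end{gather*}
Let $\tilde\theta_\phi(g)=\sum_{r\in F}\omega(g)\phi(r)$ be the associated theta series. The integral that we study is
\begin{equation}\label{descent}
D(\theta\otimes\phi)(g)=\int_{V(F)\backslash V(\A)}\theta(ug)\,\tilde\theta_\phi(ug)\,du.
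\end{equation}
Since $(t,t')^{10}(t,t')^9=(t,t')$, it is a genuine automorphic function on $\tilde L(\A)$. It is smooth and of uniform moderate growth.

At a finite place, $D$ factors through the smooth representation $\Pi_v=(\Theta_v\otimes\omega_v)_V$ of $\tilde L(F_v)$. Likewise $\FF$ factors through the twisted Jacquet module $J_v=(\Theta_v)_{U,\psi_P}$, on which $S_3$ acts.

\section{Unfolding}\label{unfolding}

Let $f=D(\theta\otimes\phi)$ and $a\in F$. Write $\tilde\theta_\phi(g)=\sum_r\omega(x_\alpha(r)g)\phi(0)$, and collapse the sum with the integration over $x_\alpha$. Since $VN=Ux_\alpha$, we get
\begin{equation}\label{unfold}
\int_{F\backslash\A}f(n(b)g)\,\psi(-ab)\,db=\int_\A\theta^{a-X^2}(x_\alpha(r)g)\;\omega(g)\phi(r)\,dr.
\end{equation}

We take first $a=1/4$. For $x=\theta\otimes\phi$, local or global, put
\[
x^*=\int\phi(r-\tfrac12)\,x_\alpha(r)\theta\,dr,
\]
and extend linearly. Since $P(X+\frac12)=\frac14-X^2$, equation \eqref{unfold} gives the first of the identities
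\begin{equation}\label{star}
W_{D(x)}(g)=\FF((gx)^*),\qquad (h_v(-1)x)^*=s_v\,x^*.
\end{equation}
The second follows from the substitution $r\mapsto1-r$. At a finite place the map $x\mapsto x^*$ is onto $\Theta_v$. The restriction of $\omega_v$ to $VN$ is compactly induced from $(U,\psi_{X^2})$, so this map induces an isomorphism
\begin{equation}\label{localstar}
(\Pi_v)_{N,\psi(b/4)}\cong J_v.
\end{equation}

We turn to $a=0$. Let $C$ be the subgroup of $U$ obtained by omitting the root $\delta$. Both $x_\delta$ and $x_{-\alpha}$ normalize $C$ and fix its character $\psi_{-X^2}$. The commutator of $x_{-\alpha}(z)$ and $x_\delta(y)$ lies in $C$, and the character takes the value $\psi(\pm yz)$ on it. We may therefore exchange the root $\delta$ for $-\alpha$ (\cite{GRS}, Lemma 7.1; for covers see \cite{FG2}, Section 2.2).

Next we expand along $x_{-\delta}$. The groups $C$, $x_{-\alpha}$ and $x_{-\delta}$ together make up $N'$. The nontrivial terms of the expansion are thus Whittaker coefficients of $\Theta$, and they vanish. Let $\psi'$ be the character of $N'$ which is trivial on $U'$ and sends $x_\eta(z)$ to $\psi(-z)$. If $\theta^{N',\psi'}$ is the corresponding Fourier coefficient, we have shown that
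\begin{equation}\label{exchange}
\theta^{-X^2}(g)=\int_\A\theta^{N',\psi'}(x_\delta(y)g)\,dy.
\end{equation}
By the same references, the left side vanishes for all data only if $\theta^{N',\psi'}$ does.

The latter coefficient does not vanish identically. Otherwise, since $T(F)$ permutes the nontrivial characters of $x_\eta$ transitively, the nonzero constant term of $\Theta$ along $U'$ would be left invariant under $x_\eta(\A)$, and so also under $x_{-\eta}(\A)$. These two groups generate a subgroup of $\tilde G(\A)$ containing $\mu_3$, which cannot fix a nonzero genuine function.

Let $t$ be a ninth power. Then $h_\beta(t)$ is central in $\tilde M'$. The constant term along $U'$ is determined by the one along $N'$, so by \eqref{chi} left translation by $h_\beta(t)$ multiplies $\theta^{N',\psi'}$ by $|t|^{22/9}$. The changes of variable in \eqref{exchange} and \eqref{unfold} each contribute $|t|^{-1}$, and $\omega$ contributes $\gamma_\psi(t)|t|^{1/2}$. Since $\frac{22}{9}-2+\frac12=\frac{17}{18}$, we have proved

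\begin{proposition}\label{constant}
The constant terms of the functions \eqref{descent} are not all zero, and they transform under the center of the torus by the character \eqref{exceptional}.
\end{proposition}

The same steps apply at a finite place $v\nmid3$, where the root exchange is the Stone--von Neumann theorem. Let $\lambda$ run over the $(N',\psi')$-equivariant functionals on $\Theta_v$, and put
\begin{equation}\label{Lambda}
\lambda'(\theta)=\int_{F_v}\lambda(x_\delta(y)\theta)\,dy,\qquad
\Lambda(\theta\otimes\phi)=\int_{F_v}\lambda'(x_\alpha(r)\theta)\,\phi(r)\,dr.
\end{equation}
Then $\lambda'$ is $(U,\psi_{-X^2})$-equivariant, and $\lambda\mapsto\Lambda$ is a bijection onto the dual of the Jacquet module $(\Pi_v)_N$. This space is nonzero, by the argument with $\mu_3$ applied to $(\Theta_v)_{U'}$.

\section{Analysis at the Places Prime to $3$}\label{local}

In this section $v\nmid3$ is a finite place at which $\psi$ has conductor $\OO$, and we drop $v$ from the notation. Put $\theta_{a,b}=\varpi^{(a,b)}\theta_0$. If a root $\rho$ takes the value $m$ on $(a,b)$, then $\theta_{a,b}$ is fixed by $x_\rho(\fp^m)$. Put $\lambda_{a,b}=\lambda(\theta_{a,b})$. By the Iwasawa decomposition these numbers determine $\lambda$, and they vanish for $a<0$.

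Let $y$ be $(0,9)$ or $(3,9)$. Then $\varpi^y$ is central in $\tilde T$ and dominant for $N'$. Lemma~\ref{iwahori}, applied to $\varpi^y\theta_0-\chi(\varpi^y)\theta_0$, shows that for $g\in\tilde M'$
\begin{equation}\label{hecke}
\int_\OO\lambda(g\,x_\eta(z)\,\varpi^y\theta_0)\,dz=\chi(\varpi^y)\,\lambda(g\theta_0).
\end{equation}
Taking $g=\varpi^{(a,b)}$ and using \eqref{chi}, we find that
\begin{equation}\label{periodic}
\lambda_{a,b+9}=q^{-22}\lambda_{a,b},\qquad \lambda_{a+3,b}=q^{10}\lambda_{a,b}\qquad(a\geq0).
\end{equation}

Now take $y=(3,9)$ and $g=\varpi^{(a,b-9)}w_\eta(1)$, with $a=0$ or $a=2$. The right side of \eqref{hecke} is $\lambda_{a+3,b}$. The left side is
\[
\int_\OO\lambda\big(\varpi^{(a-3,b-9)}\,x_{-\eta}(z\varpi^{-3})\,\theta_0\big)\,dz.
\]
The region $z\in\fp^3$ contributes zero because $a-3<0$. For $z=-\varpi^k/\epsilon$, with $0\le k\le2$ and $\epsilon$ a unit, we have
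\[
x_{-\eta}(z\varpi^{-3})\,\theta_0=x_\eta(-\varpi^{3-k}\epsilon)\,h_\eta(\varpi^{3-k}\epsilon)\,\theta_0
=(\epsilon,\varpi)^{6k}\,x_\eta(-\varpi^{3-k}\epsilon)\,\varpi^{(3-k)\eta^\vee}\theta_0.
\]
Hence
\[
\lambda_{a+3,b}=\sum_{k=0}^2q^{-k}\,\lambda_{a+3-2k,\,b-3k}\int_{\OO^\times}(\epsilon,\varpi)^{6k}\,\psi(\varpi^{a-k}\epsilon)\,d\epsilon.
\]
For $a=2$ the integrals with $k=1,2$ vanish, so $\lambda_{5,b}=0$. For $a=0$ the term $k=2$ vanishes, and $\lambda_{3,b}=q^{-1/2}g_6\,\lambda_{1,b-3}$. Together with \eqref{periodic} this gives
\begin{equation}\label{cubic}
\lambda_{2,b}=0,\qquad \lambda_{0,b}=q^{-21/2}\,g_6\,\lambda_{1,b-3}.
\end{equation}
These are the Hecke relations of the cubic theta function on $\tilde M'$.

Next we evaluate $\lambda'(\theta_{a,b})$ for $0\le a\le 8$. The vector $\theta_{a,b}$ is fixed by $x_{-\alpha}(\fp^{b-2a})$, so the first integrand in \eqref{Lambda} is supported in $\fp^{2a-b}$. It is constant on $\fp^{3a-b}$. For $y=\varpi^{3a-b-i}\epsilon$ with $1\le i\le a$, use the fact that $x_\delta(z)\in x_{-\delta}(1/z)h_\delta(z)K$ when $|z|>1$. Since $\lambda$ is invariant under $x_{-\delta}$, the integrand depends on the unit $\epsilon$ through the factor $(\epsilon,\varpi)^{10i}$. This character is nontrivial, so these $y$ contribute zero. Thus
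\begin{equation}\label{lambdaprime}
\lambda'(\theta_{a,b})=q^{b-3a}\,\lambda_{a,b}\qquad(0\le a\le8).
\end{equation}

By \eqref{periodic} and \eqref{cubic}, $\lambda$ is determined by $\lambda_{0,0},\dots,\lambda_{0,8}$. So $1\le\dim\Pi_N\le9$. The commutator of $h(t)$ and $h(t')$ is $(t,t')^2$, and therefore every irreducible genuine representation of the torus of $\tilde L$ has dimension $9$. Hence $\Pi_N$ is irreducible. By \eqref{periodic} and the computation preceding Proposition~\ref{constant}, its central character is \eqref{exceptional}.

The supercuspidal part of a smooth representation of $\tilde L$ is a direct summand. In the complementary summand of $\Pi$ every irreducible subquotient has a nonzero Jacquet module. By exactness that summand is irreducible, and by Frobenius reciprocity it is $\vartheta_v$. We record this.

\begin{proposition}\label{localdescent}
The representation $\Pi_v$ is the direct sum of $\vartheta_v$ and a representation whose Jacquet module is zero.
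\end{proposition}

Let $\phi_0$ be the characteristic function of $\frac12+\OO$, and put $x_0=\theta_0\otimes\phi_0$. This vector is even, and $x_0^*=\theta_0$. Let $u_v$ be its image in $\vartheta_v$. For $v\mid2$ we call $u_v$ the {\sl plus vector}. For $v\nmid2$ it is the spherical vector, and by Lemma~\ref{iwahori} the image of $x_0$ in $\Pi_v$ has no other component.

For the rest of this section $v\nmid6$, so that $\phi_0$ is the characteristic function of $\OO$. For $j\geq0$ let $c_j\in J$ be the class of $q^j(h(\varpi^j)x_0)^*$. The definitions and \eqref{lambdaprime} give
\begin{equation}\label{cj}
c_j=g_9^{\,j}\,q^{3j/2}\,\theta_{0,j},\qquad \Lambda(h(\varpi^j)x_0)=g_9^{\,j}\,q^{3j/2}\,\lambda_{0,j}.
\end{equation}
We compare these classes with others by the following consequence of Lemma~\ref{iwahori} and \eqref{localstar}:
\begin{quote}
$(\ast)$ If $x$ and $x'$ are fixed by $\bar n(\fp)$ and $h(1+\fp)$, and $\Lambda(x)=\Lambda(x')$ for all $\lambda$, then $x^*=x'^*$ in $J$.
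\end{quote}
The invariance condition holds for $h(\varpi^j)x_0$ with $j\geq0$, and for $\theta_{a,b}\otimes\phi_0$ whenever $2b-3a\geq-1$.

Let $x=\theta_{1,1}\otimes\phi_0$. The vector $\theta_{1,1}$ is fixed by $x_\alpha(\fp)$ and by $x_\beta(\fp^{-1})$. By \eqref{translate}, a $(U,\psi_Q)$-equivariant functional therefore vanishes on $x_\alpha(r)\theta_{1,1}$ unless $Q(r)\in\fp$. We apply this with $Q=-X^2$ and with $Q=P$, and obtain
\[
\Lambda(x)=q^{-1}\lambda'(\theta_{1,1})=q^{-3}\lambda_{1,1},\qquad
x^*=q^{-1}\big(\theta_{1,1}+x_\alpha(1)\theta_{1,1}\big)\quad\text{in }J.
\]
On the other hand, \eqref{cj} and \eqref{cubic} give
\[
\Lambda(h(\varpi^4)x_0)=q^6\lambda_{0,4}=q^{-9/2}g_6\,\lambda_{1,1}=q^{-3/2}g_6\,\Lambda(x).
\]
By $(\ast)$ it follows that
\[
c_4=q^{3/2}g_6\,\big(\theta_{1,1}+x_\alpha(1)\theta_{1,1}\big).
\]
Now $s\theta_{0,1}=\theta_{0,1}$, $s'\theta_{0,1}=\theta_{1,1}$ and $s\theta_{1,1}=x_\alpha(1)\theta_{1,1}$. So the two vectors in parentheses are $\sigma^{-1}\theta_{0,1}$ and $\sigma\theta_{0,1}$. Since $g_9^2=1$, we get $c_4=g_6g_9(\sigma+\sigma^{-1})c_1$.

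Suppose next that $j\not\equiv1\bmod3$, and choose $0\le k\le8$ with $k\equiv2j\bmod9$. Let $x=\theta_{k,2k}\otimes\phi_0$. The element $\varpi^{(k,2k)}$ commutes with $x_{\pm\alpha}$ and with $S_3$. Hence $x^*=\theta_{k,2k}$ is fixed by $S_3$, and $\Lambda(x)=q^{-k}\lambda_{k,2k}$.

If $3\mid j$, then $3\mid k$ and $2k\equiv j\bmod 9$. If $j\equiv2\bmod3$, then $k\equiv1\bmod3$ and $2k+3\equiv j\bmod9$. In either case \eqref{periodic} and \eqref{cubic} show that $\lambda_{k,2k}$ is $\lambda_{0,j}$ times a nonzero constant independent of $\lambda$. By $(\ast)$, $c_j$ is a multiple of $x^*$. We have proved

\begin{proposition}\label{action}
Let $\fp\notin S$. The class $c_1$ is fixed by $s$, and $c_j$ is fixed by $S_3$ whenever $j\not\equiv1\bmod3$. Moreover
\[
c_4=\kappa(\fp)\,(\sigma+\sigma^{-1})\,c_1.
\]
\end{proposition}

\section{Analysis of $\tau_f$}\label{global}

We now identify the functions $D(x)$. By Proposition~\ref{constant} they are square integrable, since $17/18<1$. Let $D_0(x)$ be the projection of $D(x)$ to the orthogonal complement of the cusp forms. On that complement a function is determined by its constant term. So $D_0(x)$ is an eigenfunction of the center of the enveloping algebra, and hence lies in the residual spectrum. By Langlands' description of that spectrum, which holds for covers \cite{M-W}, and by the shape of its constant term, $D_0(x)$ is a smooth vector in the closure of $\vartheta$. Proposition~\ref{constant} also shows that $D_0\neq0$.

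Let $\mathcal C$ be the closed span of the irreducible genuine cuspidal representations $\pi$ of $\tilde L(\A)$ such that $\pi_v\cong\vartheta_v$ for almost all $v$. At almost all places the component of $x$ is $x_0$, whose image in $\Pi_v$ generates $\vartheta_v$. Therefore $D(x)-D_0(x)\in\mathcal C$.

To control $\mathcal C$ we quote the following part of Flicker's correspondence (\cite{Fl}, Section 5; see also the summary in \cite{FG3}, Section 1). Let $\tilde\pi$ be an irreducible genuine cuspidal representation of the untwisted $n$-fold cover of $GL_2(\A)$, almost all of whose components are unramified theta representations. Then there is a Hecke character $\xi$ such that $\tilde\pi_v$ corresponds to $\xi_v\circ\det$ for almost all $v$, and the scalar matrix $z^n$ acts on $\tilde\pi$ by $\xi(z)^2$. The set of places where $\xi_v$ is nontrivial on $\mu_n$ is not empty. These places are finite, and $\tilde\pi_v$ is supercuspidal there.

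Let $\pi\subset\mathcal C$ be irreducible. We pass to $GL_2$ as in \cite{L-L}. Let $Z$ be the central subgroup of scalar matrices $z^{18}$, $z\in\A^\times$. It meets $\tilde L(\A)$ in the compact group $\prod_v\{h_v(\pm1)\}$. Extend the character by which this group acts on $\pi$ to a unitary character of $Z$ trivial on its rational points. An element of $F^\times$ which is everywhere locally a $36$-th power is a $36$-th power. It follows that the cuspidal spectrum of the cover of $GL_2$ with this central character is induced from that of $\tilde L$, through the cocompact subgroup $GL_2(F)Z\tilde L(\A)$.

Hence $\pi$ occurs in the restriction of an irreducible cuspidal $\tilde\pi$. An unramified component of $\tilde\pi$ whose restriction contains $\vartheta_v$ is a theta representation, as one sees from its Jacquet module. So Flicker's result applies. If $\zeta$ is a primitive $36$-th root of unity, then $h_v(-1)$ is the scalar $\zeta^{18}$, and it acts by $\xi_v(\zeta^2)$. Since $\zeta^2$ generates $\mu_{18}$, we conclude:

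\begin{lemma}\label{parity}
Every irreducible $\pi\subset\mathcal C$ is even at all archimedean places and odd at some finite place. In particular, if $x$ is even at all finite places then $D(x)=D_0(x)$.
\end{lemma}

Let $v$ be archimedean. By the Lemma every $D(x)$ is even at $v$. The vectors $x^*$ are dense in $\Theta$, so \eqref{star} gives $\FF(s_v\theta)=\FF(\theta)$ for all $\theta$. Conjugating by means of \eqref{invariance}, we see that $\FF$ is invariant under every transposition at $v$, and so under $S_3$ at $v$. Consequently
\begin{equation}\label{finite}
\FF(\rho\,\theta)=\FF(\theta)\qquad\text{for $\rho\in S_3$, acting at all {\sl finite} places at once.}
\end{equation}

Now let $f\in\vartheta$ be unramified outside $S$. By Proposition~\ref{localdescent} and Schur's lemma, the nonzero map $D_0$ is the tensor product of an equivariant map at $S$ with the projections $\Pi_v\to\vartheta_v$ for $v\notin S$. As $\vartheta$ is irreducible, $f=D_0(x)$ for some $K_\infty$-finite vector $x=x_S\otimes\bigotimes_{v\notin S}x_0$. Averaging over the elements $h_v(-1)$, we may assume that $x$ is even at all finite places. Then $f=D(x)$ by Lemma~\ref{parity}.

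Let $S_3$ act on $\otimes_{v\in S}\Theta_v$ at all finite places of $S$ at once, and put $e=\frac13(1+\sigma+\sigma^{-1})$. Since $*$ is surjective at finite places, we can write $x_S=x_++x_-$ with $x_+^*=e\,x_S^*$, without changing the archimedean data. By \eqref{star}, $x_S^*$ is fixed by $s$. So $x_+^*$ is fixed by $S_3$, while $(\sigma+\sigma^{-1})x_-^*=-x_-^*$. Put $f_\pm=D(x_\pm\otimes\bigotimes_{v\notin S}x_0)$. Then $f=f_++f_-$, and by \eqref{star}
\begin{equation}\label{tauF}
\tau_{f_\pm}\Big(\prod\fp^{2j_\fp}\Big)=\FF\Big(x_\pm^*\otimes\bigotimes_{\fp\notin S}c_{j_\fp}\Big).
\end{equation}

Call a square ideal $\fk$ prime to $S$ {\sl neutral} if none of its exponents is $2$ modulo $6$. By Proposition~\ref{action}, the classes attached to a neutral ideal in \eqref{tauF} are fixed by $S_3$. So \eqref{finite} gives $\tau_{f_-}(\fk)=0$. For a prime $\fp\nmid\fk$, write $c_\fk$ for the product of the classes of $\fk$ away from $\fp$. Then Proposition~\ref{action} and \eqref{finite} give
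\begin{align*}
\tau_{f_\pm}(\fk\fp^8)&=\kappa(\fp)\,\FF\big(x_\pm^*\otimes c_\fk\otimes(\sigma+\sigma^{-1})c_1\big)\\
&=\kappa(\fp)\,\FF\big((\sigma^{-1}+\sigma)x_\pm^*\otimes c_\fk\otimes c_1\big).
\end{align*}
The operator $\sigma+\sigma^{-1}$ acts on $x_+^*$ by $2$ and on $x_-^*$ by $-1$, which yields \eqref{intro}.

For pairwise coprime squarefree $\fa_0,\fa_1,\fa_2$, prime to $S$ and to $\fk$, define $A(\fa_0,\fa_1,\fa_2)$ by the right side of \eqref{tauF} for $f_+$. Here we place $\sigma^ic_1$ at the primes dividing $\fa_i$, and the classes of $\fk$ at the other primes. By \eqref{finite} with $\rho=\sigma$, the function $A$ is invariant under cyclic permutations. By \eqref{finite} with $\rho=s$, it is invariant under the exchange of $\fa_1$ and $\fa_2$. Expanding $c_4$ at each prime dividing $\fb$, we arrive at the following result.

\begin{theorem}\label{general}
Let $F$ be a number field containing $\mu_{36}$, and let $f\in\vartheta$ be unramified outside $S$. Then $f=f_++f_-$, where $f_\pm\in\vartheta\oplus\mathcal C$ are unramified outside $S$ and have the following properties for every neutral ideal $\fk$.\\
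{\bf 1)} We have $\tau_{f_-}(\fk)=0$, and for every prime $\fp\notin S$ not dividing $\fk$,
\[
\tau_{f_+}(\fk\fp^8)=2\,\kappa(\fp)\,\tau_{f_+}(\fk\fp^2),\qquad
\tau_{f_-}(\fk\fp^8)=-\kappa(\fp)\,\tau_{f_-}(\fk\fp^2).
\]
{\bf 2)} There is a symmetric function $A$ of three ideals such that, for all coprime squarefree $\fa$ and $\fb$ prime to $S$ and to $\fk$,
\[
\tau_{f_+}(\fk\,\fa^2\fb^8)=\kappa(\fb)\sum_{\fb=\fb_1\fb_2}A(\fa,\fb_1,\fb_2).
\]
\end{theorem}

Cusp forms may enter because $e$ acts at several places at once, and so need not preserve evenness at each of them. This difficulty disappears when $e$ acts at only one place.

Suppose that $F$ has a single place $v_3$ above $3$, and that $\psi$ has conductor $\OO$ at all other finite places. Both conditions can be met for $\mathbb{Q}(\mu_{36})$, whose different is principal. Let $S$ consist of the places dividing $6\infty$. Let $\vartheta^\circ$ be the space of $f\in\vartheta$ whose component at each finite $v\neq v_3$ is $u_v$.

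Proposition~\ref{localdescent} holds above $2$ as well. So for $f\in\vartheta^\circ$ we may take the component of $x$ to be $x_0$ at every finite $v\ne v_3$. Since $x_0^*=\theta_0$ is fixed by $S_3$, the operator $e$ acts only at $v_3$, and $x_\pm$ may be taken to have the component $x_0$ above $2$. The vectors $x_\pm^*$ are fixed by $s$ at $v_3$. By \eqref{star} we may therefore average $x_\pm$ over $h_{v_3}(\pm1)$ without changing $x_\pm^*$. They are then even at all finite places, and Lemma~\ref{parity} shows that $f_\pm\in\vartheta^\circ$. This proves our main result.

\begin{theorem}\label{main}
Suppose that $F\supset\mu_{36}$ has a single place above $3$, and that $\psi$ has conductor $\OO$ at the other finite places. Then every theta function $f\in\vartheta^\circ$ is the sum of two theta functions $f_+,f_-\in\vartheta^\circ$ which satisfy parts {\bf 1)} and {\bf 2)} of Theorem~\ref{general}, with $S$ the set of places dividing $6\infty$. In particular, for every prime $\fp\nmid6$,
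\[
\tau_f(\fp^8)=g_6(\fp)\,g_9(\fp)\,\tau_{f'}(\fp^2),
\]
where $f'=2f_+-f_-\in\vartheta^\circ$ does not depend on $\fp$.
\end{theorem}

As a check on the Gauss sums, replace $\varpi$ by $\epsilon\varpi$ for a unit $\epsilon$. This multiplies $\tau_f(\fp^{2j})$ by $(\epsilon,\varpi)^{j^2}$ and $g_i(\fp)$ by $(\epsilon,\varpi)^i$. The two sides change in the same way, because $16=6+9+1$.

\section{Nontriviality of the Relations}\label{nontrivial}

We do not prove that any prescribed coefficient is nonzero. We show instead that the Whittaker coefficient we have used does not vanish identically, and that the relations are not forced locally.

Suppose that $W_f=0$ for all $f\in\vartheta$. Then the coefficients of $f$ at all nonzero squares vanish. The product of $f$ with the complex conjugate of $\tilde\theta_\phi$ lives on a $9$-fold cover of $L$. Its constant term $\Phi$ is then the product of the two constant terms. For suitable data $\Phi$ is nonzero, and it lies in the principal series induced from $|t|^{1+4/9}$.

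Subtract from the product the Eisenstein series attached to $\Phi$. The difference is square integrable, with constant term $-M(4/9)\Phi$, where $M$ is the intertwining operator. As in Section~\ref{global}, its noncuspidal part is residual. The only pole of this Eisenstein series in the right half plane is at $1/9$, so $M(4/9)\Phi=0$. But $M(4/9)$ is a product of local intertwining operators, whose unramified factors multiply to a partial $\zeta(4)/\zeta(5)$. The local principal series at $4/9$ are irreducible (\cite{K-P}, Sections I.2 and I.6), so $M(4/9)$ is injective. This is a contradiction.

Now let $v$ be as at the start of Section~\ref{local}, and write $\bar x$ for the image of $x$ in $\Pi_N$. Let $e_0$ be the image of $\theta_0\otimes1_\OO$, and put $e_k=h(\varpi^k)e_0$. By Section~\ref{local}, $e_0,\dots,e_8$ is a basis of eigenvectors for $h(\OO^\times)$, and $e_{k+9}\in\C^\times e_k$. Consider the Jacquet integral
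\[
\mathcal J(x)=\int_{F_v}\overline{w\,n(b)\,x}\;\psi(-b/4)\,db,
\]
taken over a sufficiently large fractional ideal. It factors through the twisted Jacquet module of $\vartheta_v$. For $b\notin\OO$ we use $w\,n(b)=n(-1/b)\,h(-1/b)\,\bar n(1/b)$.

Suppose that $v\nmid2$, and let $x=h(\varpi^j)x_0$. After the substitution $b\mapsto\varpi^{2j}b$, the region $b\in\OO$ contributes a nonzero multiple of $e_{-j}$. The region $|b|=q^k$ contributes $e_{k-j}$ times a multiple of
\[
\int_{\OO^\times}(\epsilon,\varpi)^{-k}\,\psi(-\varpi^{2j-k}\epsilon/4)\,d\epsilon.
\]
For $j\le4$ this integral vanishes unless $k=2j+1$. Using \eqref{localstar}, we get $\mathcal J(c_1)\in\C^\times e_{-1}+\C e_2$ and $\mathcal J(c_4)\in\C e_5$. Hence $c_1\notin\C c_4$. Also $c_4\neq0$, by Proposition~\ref{action} and the invertibility of $\sigma+\sigma^{-1}$.

Suppose that $v\mid2$, and let $x=x_0$. The space of functions on $\frac12\OO/\OO$ is stable under the inverse image of $SL_2(\OO)$. For $\phi$ in this space the image of $\theta_0\otimes\phi$ in $\Pi_N$ is $\phi(0)e_0$, because $\lambda'(x_\alpha(r)\theta_0)=0$ unless $r\in\OO$. For $b\in\OO$ we have $n(b)x_0=\psi(b/4)x_0$. So this region contributes $(\omega(w)\phi_0)(0)\,e_0$, which is not zero.

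The region $|b|=q$ contributes a multiple of $e_1$. For $|b|\geq q^2$, the vector $\overline{w\,n(b)x_0}$ is unchanged when $b$ is multiplied by an element of $1+4\fp$. Indeed, such units are $18$-th powers and $\bar n(4\OO)$ fixes $x_0$. The average of $\psi(-b/4)$ over these multiples is zero, so this region contributes nothing. Hence $\mathcal J(x_0)\neq0$. We summarize.

\begin{proposition}
The Whittaker coefficient $W_f$ is not identically zero on $\vartheta$. The plus vectors $u_v$, $v\mid2$, have nonzero image in the twisted Jacquet module of $\vartheta_v$. For $\fp\notin S$, the values of the spherical Whittaker functions of $\vartheta_\fp$ at $h(\varpi)$ and $h(\varpi^4)$ can be prescribed arbitrarily. In particular, the relations of Theorems~\ref{general} and \ref{main} do not follow from the Hecke relations.
\end{proposition}

\end{document}
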